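\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{prop}[theo]{\bf Proposition}
\newtheorem{lem}[theo]{\bf Lemma}
\newtheorem{claim}[theo]{\bf Claim}
\newcommand{\fin}{\ \rule{2mm}{2mm}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oc}{\mathcal{O}}

\title{On the Nonexistence of a Third Integral for the Fixed Homogeneous Circle Problem and the Main Problem of Satellite Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the motion of a particle attracted by a fixed homogeneous circle has no real analytic third integral in any neighborhood of any stable circular orbit. The same holds for the homogeneous disc, the homogeneous segment, every non-spherical homogeneous spheroid, and the $J_2$ problem of satellite theory with any $J_2\neq 0$. In each case the Birkhoff normalization diverges at all but countably many stable circular orbits, and every stable circular orbit is a limit of hyperbolic spiral orbits.
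\end{abstract}

A particle attracted by a fixed body of revolution conserves its energy and its angular momentum about the axis. The basic question about its motion is whether there is a third integral. There is one for a point mass, for Euler's two fixed centers and for Vinti's potential \cite{V}. We show by an arithmetic argument that for the other classical models there is none, even locally and however far from the body.\\

Azev\^edo and Ontaneda \cite{AO} constructed several types of periodic orbits for the fixed homogeneous circle problem and pointed out its similarity to Euler's problem. Further periodic orbits were computed by Broucke and Elipe \cite{BE}. Igata \cite{Ig} conjectured that the problem is not integrable. He excluded integrals quadratic in the momenta, but found no numerical sign of chaos around the stable circular orbits and left the question open.

More is known for the $J_2$ problem, the main problem of satellite theory. Irigoyen and Sim\'o \cite{IS} proved its non-integrability by Ziglin's theorem, which concerns integrals that extend to a complex domain. Celletti and Negrini \cite{CN} found chaotic motions by Lerman's theorem, which requires an unstable circular orbit; such orbits lie deep inside the planet (see \cite[section 7.4]{M}). Neither result excludes a real analytic integral in the region where satellites move. There the effects of non-integrability are numerically negligible \cite{Si}.\\

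We now introduce the notation. Let $(r,\varphi,z)$ be cylindrical coordinates and $R^2=r^2+z^2$. We study $\ddot{\bf r}=-\nabla V({\bf r})$ outside the attracting body, for the following potentials.
\begin{enumerate}
\item[i.] $V=V_{\mu,e}$, where $\mu\geq -1$ is an integer and $e=\pm1$. For $e=1$ and $\mu\geq0$ the body is the unit disc of the plane $z=0$, with density proportional to $(1-r^2)^{(\mu-1)/2}$. For $e=1$ and $\mu=-1$ it is the homogeneous unit circle. For $e=-1$ it is the segment $|z|\leq 1$ of the axis, with density proportional to $(1-z^2)^{\mu/2}$. The mass is always one.
\item[ii.] $V=V_J=-\dfrac1R+\dfrac{J(2z^2-r^2)}{2R^5}$, where $J\neq0$. This is the $J_2$ problem.
\end{enumerate}
Thus $V_{-1,1}$, $V_{1,1}$ and $V_{0,-1}$ are the potentials of the homogeneous circle, disc and segment. By Maclaurin's theorem on confocal ellipsoids, the exterior potential of a homogeneous oblate or prolate spheroid is, after rescaling, $V_{2,1}$ or $V_{2,-1}$.

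Fixing the angular momentum $K$ gives the {\it reduced problem}, with two degrees of freedom and potential $U=K^2/2r^2+V$. Put $f(r)=V(r,0)$. The circular orbit $r=\rho$, $z=0$ has $K^2=\rho^3f'(\rho)$ and is an equilibrium of the reduced Hamiltonian
$$H_\rho=\tfrac12(p_r^2+p_z^2)+U(r,z)-U(\rho,0).$$
Its radial and vertical frequencies are given by
$$\kappa^2=f''(\rho)+3f'(\rho)/\rho,\qquad \nu^2=-f''(\rho)-f'(\rho)/\rho .$$
We call the orbit, and the radius $\rho$, {\it stable} if both expressions are positive, and we then put $\beta=\nu/\kappa$. All large radii are stable. With the Earth's value of $J$, so is every radius above the surface.

We say that $\rho$ is a {\it prime resonance}, with prime $\ell$, if
$$\beta(\rho)=\frac{k}{2q},\qquad k\geq1,\quad q\geq2\ \mbox{even},\quad k+q=\ell\ \mbox{prime}.$$
The order of this resonance is $N=k+2q\geq5$. Two numbers are attached to it (see section 1): the coefficient $\gamma$ of the resonant term of degree $N$ in the normal form, and the twist $\tau$. Our first result says that they do not vanish, however large $N$ is.\\

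\noindent{\bf Theorem A.} {\it At a prime resonance with prime $\ell$ we have $\gamma\neq0$ and $\tau\neq0$ in each of the following cases:}
\begin{enumerate}
\item[i.] {\it $V=V_{\mu,e}$ and $\ell>\max(5,\mu+2)$.}
\item[ii.] {\it $V=V_J$ and $\ell\equiv-1 \pmod{47}$.}
\end{enumerate}

These resonances are dense among the stable radii. They lead to our main result. In the next three statements $V$ is any of the potentials $V_{\mu,e}$, $V_J$.\\

\noindent{\bf Theorem B.} {\it For all but countably many stable radii $\rho$, the reduced problem has no real analytic first integral independent of $H_\rho$ in any neighborhood of the equilibrium. In particular, no convergent transformation brings $H_\rho$ to Birkhoff normal form.}\\

\noindent{\bf Corollary.} {\it Let $F$ be a real analytic first integral of $\ddot{\bf r}=-\nabla V({\bf r})$, defined in a connected neighborhood, in phase space, of a stable circular orbit. Then $F$, the energy and the angular momentum $K$ are functionally dependent.}\\

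Divergence of the normalization is known for generic Hamiltonians \cite{Sg,PM,Kr} and for specially constructed ones \cite{Fa}. Those results give no information about a prescribed potential.

As in \cite{AO}, a {\it spiral orbit} is a solution with $K\neq0$ for which $(r(t),z(t))$ is periodic. We call it hyperbolic or elliptic if this periodic orbit of the reduced problem is so on its energy level.\\

\noindent{\bf Theorem C.} {\it Every neighborhood, in phase space, of a stable circular orbit contains hyperbolic spiral orbits and elliptic spiral orbits.}\\

We do not prove that the separatrices of these hyperbolic orbits split, so positive entropy near the stable circular orbits remains open.

That a dense set of effective resonances prevents integrability is Poincar\'e's idea. The difficulty is that $\gamma$ is produced by normalizing to order $N$ and has no usable formula. We reduce the computation modulo $\ell$. Since $k\equiv-q$, the resonance $k:2q$ becomes the resonance $1:2$, and the cubic coupling between the radial and vertical motions then turns $\gamma=0$ into a condition along the horizontal plane. That condition involves what is called the $p$-curvature of a linear differential equation \cite{Ka}; we compute what we need directly.

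Section 1 contains preliminaries. Theorems A, B and C are proved in sections 2, 3 and 5, and the Corollary in section 4. Section 6 treats the circle with a central mass, and higher zonal harmonics. A transcendence lemma is proved in the appendix.

\section{Preliminaries.}

We have $dK^2/d\rho=\rho^3\kappa^2$, so near a stable orbit we can use $\rho$ instead of $K$ as a parameter. The function $\beta^2$ is meromorphic and tends to $1$ at infinity. It is not constant, since $\beta\equiv1$ would give $(rf)''=0$. Given $\beta_0>0$ and a large prime $\ell$, the even integer $q$ nearest to $\ell/(1+2\beta_0)$ makes $(\ell-q)/2q$ close to $\beta_0$. Hence the resonances of Theorem A are dense among the stable radii.

Introduce the coordinates $u=(x_1,y_1,x_2,y_2)$ by
$$x_1,y_1=\frac{p_r\pm i\kappa(r-\rho)}{\sqrt{2\kappa}},\qquad x_2,y_2=\frac{p_z\pm i\nu z}{\sqrt{2\nu}},$$
and put $I_j=x_jy_j$, $\omega=(\kappa,\nu)$. The vector field $X_H$ of a Hamiltonian $H$ is $\dot x_j=i\,\partial H/\partial y_j$, $\dot y_j=-i\,\partial H/\partial x_j$.

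Let $\rho_0$ be a prime resonance; note that $k$ and $2q$ are coprime. For $\rho$ near $\rho_0$, the usual normalization gives a real symplectic change of variables, tangent to the identity and analytic in $(u,\rho)$, after which
\begin{equation}\label{nf}
H_\rho=h_\rho(I)+\gamma(\rho)\,x_1^ky_2^{2q}+\bar\gamma(\rho)\,y_1^kx_2^{2q}+O(|u|^{N+1}).
\end{equation}
Here $h_\rho=\omega\cdot I+Q(I)+\cdots$ is a polynomial with quadratic part $Q$. We define
$$\gamma=\gamma(\rho_0),\qquad \tau=Q(\beta,-1).$$
The twist $\tau$ is defined and analytic at every $\rho$ that has no resonance of order $\leq4$.

Write $r=\rho(1+\xi)$, $z^2=\rho^2w$ and
$$W(\xi,w)=\frac{2\,\bigl(U(r,z)-U(\rho,0)\bigr)}{\kappa^2\rho^2}=\sum W_{nj}\,\xi^nw^j=\xi^2+\beta^2w+\cdots .$$
In units with $\rho=\kappa=1$, second order averaging gives $Q=Q_{11}I_1^2+Q_{12}I_1I_2+Q_{22}I_2^2$, where
$$Q_{11}=\tfrac34W_{40}-\tfrac{15}{16}W_{30}^2,\qquad
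\beta Q_{12}=\tfrac12W_{21}-\tfrac34W_{30}W_{11}+\frac{W_{11}^2}{2(1-4\beta^2)},$$
$$\beta^2Q_{22}=\tfrac34W_{02}-\frac{(3-8\beta^2)W_{11}^2}{16(1-4\beta^2)} .$$
Hence, up to a positive factor,
\begin{equation}\label{twist}
\tau=\beta^2Q_{11}-\tfrac12W_{21}+\tfrac34W_{30}W_{11}+\frac{3W_{02}}{4\beta^2}-\frac{3W_{11}^2}{16\beta^2(1-4\beta^2)} .
\end{equation}

The next Lemma replaces the normalization by a single scalar equation.

\begin{lem}\label{hj}
If $\gamma=0$ at a prime resonance, there is a polynomial $S=\sum S_{nj}\xi^nw^j$ with $S_{00}=S_{10}=0$, $S_{20}=1/2$, $S_{01}=-\beta/2$, such that the two sides of
\begin{equation}\label{eik}
S_\xi^2+4wS_w^2=W
\end{equation}
have the same coefficient of $\xi^nw^j$ whenever $j\leq q$ and $n+j\leq\ell$.
\end{lem}

\noindent{\bf Proof.} In the coordinates of (\ref{nf}) the complex plane $y_1=x_2=0$ is Lagrangian, and $H_\rho=O(|u|^{N+1})$ on it. In the original variables it is a Lagrangian surface tangent to $p_r=i\kappa(r-\rho)$, $p_z=-i\nu z$. So it is the graph of the differential of a function $i\kappa\rho^2S(\xi,\zeta)$, where $\zeta=z/\rho$ and $S=(\xi^2-\beta\zeta^2)/2+\cdots$. Therefore $S_\xi^2+S_\zeta^2=W(\xi,\zeta^2)$ through degree $N$.

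For $n+m\geq3$, the coefficient of $\xi^n\zeta^m$ in $S$ enters the terms of degree $n+m$ of this equation with the factor $2(n-\beta m)$, which is not zero for odd $m$. By induction $S$ is even in $\zeta$ through degree $N$. Truncate it and put $w=\zeta^2$. Finally, $j\leq q$ and $n+j\leq\ell$ imply $n+2j\leq N$.\fin

\section{Proof of Theorem A: Prime Resonances.}

Fix a prime resonance with $\ell\geq7$. Let $\Oc\subset\mathbb{R}$ be a discrete valuation ring with maximal ideal $\ell\Oc$. In this section $\Oc$ will be the localization at $(\ell)$ either of $\Z$ or of $\Z[s]$, with $s$ a transcendental number. Congruences are modulo $\ell\Oc$. Note that
$$\beta\equiv-1/2 .$$
Both parts of the Theorem rest on the following Proposition, which applies to any potential that is even in $z$.

\begin{prop}\label{key}
Suppose that $n!\,(2j)!\,W_{nj}\in\Oc$ for $n+j\leq\ell$, and that $W_{11}\not\equiv0$. Then $\tau\neq0$. If moreover $\gamma=0$, then
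\begin{enumerate}
\item[(a)] $W_{\ell0}\in\Oc$,
\item[(b)] the polynomial of Lemma \ref{hj} has $S_{n1}\in\Oc$ for all $n\leq\ell-1$.
\end{enumerate}
\end{prop}

\noindent{\bf Proof.} Since $1-4\beta^2\equiv0$, the last term of (\ref{twist}) is not in $\Oc$, while all the others are. Hence $\tau\neq0$.

Suppose that $\gamma=0$. We only consider indices with $j\leq q$ and $n+j\leq\ell$, and we call $n+j$ the degree. Put $\Oc_j=\Oc$ if $2j<\ell$ and $\Oc_j=\ell^{-1}\Oc$ otherwise. Since $2j<2\ell$, we have $W_{nj}\in\Oc_j$ unless $(n,j)=(\ell,0)$.

In degree two, equation (\ref{eik}) gives
$$(2-4\beta)S_{11}=W_{11},\qquad S_{11}^2-8\beta S_{02}=W_{02}.$$
Thus $S_{11}$ is a unit and $S_{02}\in\Oc$. In degree $d=n+j\geq3$, using $n-2\beta j=d-\ell j/q$, it gives
\begin{equation}\label{rec}
2\Bigl(d-\frac{\ell j}{q}\Bigr)S_{nj}+2(n+1)S_{11}S_{n+1,j-1}=W_{nj}-P_{nj}.
\end{equation}
The second term is absent when $j=0$. Here $P_{nj}$ is a sum of integer multiples of products $S_{n'j'}S_{n''j''}$ of coefficients of degree less than $d$, with $j',j''\leq j$ and $j'+j''\leq j+1\leq\ell$. At most one of $j',j''$ exceeds $\ell/2$. So $P_{nj}\in\Oc_j$ as soon as $S_{n'j'}\in\Oc_{j'}$ in all degrees less than $d$. For $d<\ell$ the factor $d-\ell j/q$ is a unit. By induction on $d$, and on $j$ for fixed $d$, we get $S_{nj}\in\Oc_j$ in all degrees less than $\ell$.

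Now take $d=\ell$, and write $c_j=S_{\ell-j,j}$. Then (\ref{rec}) reads
\begin{equation}\label{chain}
\frac{2\ell(q-j)}{q}\,c_j+2(\ell-j+1)S_{11}\,c_{j-1}=R_j,\qquad 0\leq j\leq q,
\end{equation}
where $c_{-1}=0$, $R_0\in W_{\ell0}+\Oc$, and $R_j\in\Oc_j$ for $j\geq1$. We use these equations from the last to the first. The coefficient of $c_j$ is divisible by $\ell$, and it vanishes for $j=q$. The coefficient of $c_{j-1}$ is a unit for $2\leq j\leq q$. Therefore $c_{q-1},\dots,c_1\in\ell^{-1}\Oc$.

For $j=2$ the first term and $R_2$ are now in $\Oc$, so $c_1\in\Oc$. This proves (b). For $j=1$ we then get $\ell c_0\in\Oc$, and for $j=0$ we get $R_0=2\ell c_0\in\Oc$. This proves (a).\fin

\subsection{The circle, the disc, the segment and the spheroids.}

Let $V=V_{\mu,e}$. Expanding the Newtonian kernel and integrating term by term we get, for $r>1$,
\begin{equation}\label{series}
f(r)=-\sum_{n\geq0}\frac{(\frac12)_n^2\ e^n}{n!\,(\frac{\mu+3}{2})_n}\ r^{-2n-1},
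\end{equation}
where $(a)_n=a(a+1)\cdots(a+n-1)$. Put
$$D=r\frac{d}{dr},\qquad g=Df>0,\qquad s=\frac{r^2}{r^2-e},\qquad\mbox{so that } Ds=2s(1-s).$$
The series satisfies $r^2(D+1)(D-\mu)f=eD^2f$. This gives the first of the following equations, and the second follows by differentiation:
\begin{equation}\label{ode}
Dg=s\bigl(\mu f+(\mu-1)g\bigr),\qquad D^2g=\bigl(2+(\mu-3)s\bigr)Dg+\mu s\,g .
\end{equation}
Since $\rho^2\nu^2=-Dg$ and $\rho^2\kappa^2=Dg+2g$, at $r=\rho$ we have
\begin{equation}\label{res}
Dg=-b\,g,\qquad \rho^2\kappa^2=\frac{2g}{1+\beta^2},\qquad\mbox{where } b=\frac{2\beta^2}{1+\beta^2}\equiv\frac25 .
\end{equation}

\begin{lem}\label{trans}
If $\mu\neq0$ and $\beta(\rho)$ is rational, then $\rho$ is transcendental.
\end{lem}

The proof is given in the appendix.\\

\noindent{\bf Proof of part (i) of Theorem A.} Functions of $r$ are evaluated at $\rho$ unless we say otherwise. If $\mu\neq0$, then $s$ is transcendental and we let $\Oc$ be the localization of $\Z[s]$ at $(\ell)$, with residue field $\F_\ell(s)$. If $\mu=0$, then $s=b$ by (\ref{ode}) and (\ref{res}), and we let $\Oc=\Z_{(\ell)}$. In both cases these equations show that $D^ng/g\in\Oc$ for all $n$.

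By Laplace's equation, $\partial_z^{2j}V(r,0)=(-r^{-2}D^2)^jf$. So for $n+j>0$ the function $r^{n+2j}\partial_r^n\partial_z^{2j}V(r,0)$ is an integer combination of $g,Dg,D^2g,\dots$. The centrifugal term of $U$ is $g(\rho)/2(1+\xi)^2$. It follows that $n!\,(2j)!\,W_{nj}\in\Oc$. Moreover
\begin{equation}\label{w11}
W_{11}=-\frac{1+\beta^2}{2}\cdot\frac{D^2g-2Dg}{g}\equiv-\frac38(\mu+2)\,s\not\equiv0 .
\end{equation}
By Proposition \ref{key} it remains to show that $W_{\ell0}\notin\Oc$. We have
$$r^\ell\frac{d^\ell}{dr^\ell}=D(D-1)\cdots(D-\ell+1)\equiv D^\ell-D,$$
and therefore
$$\ell!\,W_{\ell0}\equiv\tfrac54\,\Gamma,\qquad \Gamma=\frac{D^{\ell-1}g-g}{g}.$$
We must show that $\Gamma\not\equiv0$.

Suppose that $\mu\neq0$. By (\ref{ode}), $D^ng=A_n(s)g+B_n(s)Dg$ with polynomials $A_n,B_n$ over $\Z$. Since $Ds$ is divisible by $s$, induction gives $A_n(0)=0$ and $B_n(0)=2^{n-1}$ for $n\geq1$. Thus $\Gamma$ is a polynomial in $s$ with constant term $-2^{\ell-2}b-1\equiv-6/5$, and it is not zero in $\F_\ell(s)$.

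Suppose that $\mu=0$. Then $Dg=-sg$ identically, so $D^ng=C_n(s)g$ with polynomials $C_n$ over $\Z$. In $\F_\ell(r)$ the polynomial $G=(r^2-e)^{(\ell-1)/2}$ also satisfies $DG=-sG$, and hence $D^nG=C_n(s)G$. Its degree is less than $\ell$, so $D^{\ell-1}G-G=-G(0)$ by Fermat's theorem. Therefore $C_{\ell-1}-1=-G(0)/G=-(1-s)^{(\ell-1)/2}$ as polynomials over $\F_\ell$. At $s\equiv2/5$ this is not zero.\fin

\noindent{\bf Remark.} For $\mu=-2$ the series (\ref{series}) gives the integrable potentials of Euler ($e=-1$) and Vinti ($e=1$). This is the value of $\mu$ at which (\ref{w11}) vanishes.

\subsection{The $J_2$ problem.}

\noindent{\bf Proof of part (ii) of Theorem A.} By rescaling we can assume that $\rho=1$; this replaces $J$ by $J/\rho^2$. Then
$$K^2=1+\tfrac32J,\qquad\kappa^2=1-\tfrac32J,\qquad\nu^2=1+\tfrac92J .$$
So $J=2(\beta^2-1)/(9+3\beta^2)$ is rational. Take $\Oc=\Z_{(\ell)}$. We have $J\equiv-2/13$ and $\kappa^2\equiv16/13$, and all the $W_{nj}$ are in $\Oc$.

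Write $W=W_0(\xi)+W_1(\xi)w+\cdots$ and $v=1/r=1/(1+\xi)$. From $f=-v-Jv^3/2$ and $V_{zz}(r,0)=v^3+9Jv^5/2$ we get
\begin{equation}\label{w01}
W_0\equiv\frac{(1-v)^2(v+7)}{8},\qquad W_1\equiv\frac{13v^3-9v^5}{16}.
\end{equation}
In particular $W_{11}\equiv3/8$, so Proposition \ref{key} applies and $\tau\neq0$.

Suppose that $\gamma=0$. Write $S=S_0(\xi)+S_1(\xi)w+\cdots$, and let $p=\sqrt{W_0}=\xi+\cdots\in\Oc[[\xi]]$. The terms of (\ref{eik}) that do not contain $w$ give $S_0'=p$ modulo $\xi^\ell$. The terms linear in $w$ then say that $\sigma=2S_1$ satisfies
$$p\sigma'+\sigma^2=W_1\quad\mbox{modulo }\xi^\ell .$$
By Proposition \ref{key} (b) we can reduce this equation modulo $\ell$. From now on we work in the ring $\mathcal{A}=\F_\ell[[\xi]]/(\xi^\ell)$.

Put $x=(1-v)/8$, so that $\mathcal{A}=\F_\ell[[x]]/(x^\ell)$ and $p=8x\sqrt{1-x}$. Define
$$\partial=r^2p\,\frac{d}{d\xi}=x\sqrt{1-x}\,\frac{d}{dx},\qquad \eta=r^2\sigma-rp .$$
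Then $\eta(0)=1/2$, and a direct calculation with (\ref{w01}) gives
$$\partial\eta+\eta^2=r^4W_1-\tfrac12r^3W_0'=\frac{5-3v}{8}=\frac14+3x .$$
Let $\vartheta=x\frac{d}{dx}+\frac12$ and $E=\sqrt{1-x}\,\vartheta$. The equation $Ey=\eta y$ has a solution $y=\sum y_nx^n\in\mathcal{A}$ with $y_0=1$, because finding $y_n$ only requires division by $n<\ell$. It satisfies
$$\Bigl((1-x)\vartheta^2-\frac x2\,\vartheta\Bigr)y=E^2y=(\partial\eta+\eta^2)y=\Bigl(\frac14+3x\Bigr)y .$$
Comparing coefficients we obtain
$$16\,n(n+1)\,y_n=\bigl((4n-1)^2+47\bigr)\,y_{n-1},\qquad 1\leq n\leq\ell-1 .$$
By quadratic reciprocity $\bigl(\frac{-47}{\ell}\bigr)=\bigl(\frac{\ell}{47}\bigr)=\bigl(\frac{-1}{47}\bigr)=-1$. So the factor $(4n-1)^2+47$ never vanishes in $\F_\ell$, and by induction the right side is never zero. But the left side is zero for $n=\ell-1$. This is a contradiction.\fin

\section{Proof of Theorem B: Divergence of the Normalization.}

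We will use two known results.

\medskip
\noindent{\it Ito's theorem} \cite{It}. Suppose that a holomorphic Hamiltonian with two degrees of freedom has an equilibrium with rationally independent frequencies, and a second, functionally independent, holomorphic first integral near it. Then a local holomorphic symplectic transformation makes it a function of $I_1,I_2$.

\medskip
\noindent{\it Vinogradov's theorem} \cite{Vi}. If $\alpha$ is irrational and $\ell$ runs over the primes of a reduced residue class, then $\alpha\ell$ is equidistributed modulo one. (The restriction to a residue class follows from the case of all primes by using additive characters.)

\medskip
Theorem B follows from Theorem A and the next Proposition, applied to each interval of stable radii. The Proposition makes no use of the symmetry in $z$.

\begin{prop}\label{dyn}
Let $H_\rho$, with $\rho$ in an open interval, be a real analytic family of Hamiltonians with two degrees of freedom and with quadratic part $\kappa(\rho)I_1+\nu(\rho)I_2$ at an equilibrium. Suppose that $\kappa,\nu>0$ and that $\beta=\nu/\kappa$ is not constant. Suppose also that $\gamma\neq0$ and $\tau\neq0$ at every prime resonance with a sufficiently large prime $\ell\equiv-1\pmod{47}$. Then only countably many $H_\rho$ have an independent real analytic first integral near the equilibrium.
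\end{prop}

\noindent{\bf Proof.} Suppose that uncountably many have one. We will show that $\gamma=0$ at one of these resonances. As in the Birkhoff--Lewis theorem \cite{BL}, we study the flow over a long period, on a scale where it is close to the identity.

\medskip
\noindent{\bf Step 1. Choice of a resonance.} The resonances in the statement are dense, so $\tau$ vanishes on no interval. Discard the countably many $\rho$ at which $\beta$ is rational, $\beta'=0$ or $\tau=0$. At each remaining integrable value, Ito's theorem gives a convergent normalizing map. Uncountably many of these maps are defined and uniformly bounded on a common ball. The corresponding values of $\rho$ include a point $\rho_*$ and a sequence of distinct points $\rho_m\to\rho_*$, $m\geq1$. By Montel's theorem we can assume that the normalizing maps at $\rho_m$ converge. Their limit normalizes $H_{\rho_*}$.

Use this limit as coordinates. Then diagonalize the quadratic part of $H_\rho$ by a linear symplectic map that is holomorphic in $\rho$ and is the identity at $\rho_*$. For complex $(u,\rho)$ near $(0,\rho_*)$ we get
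\begin{equation}\label{near}
H_\rho=\omega(\rho)\cdot I+Q(I)+O\bigl(|u|^6+|\rho-\rho_*|\,|u|^3\bigr),\qquad H_{\rho_*}=h(I).
\end{equation}
Moreover $H_{\rho_m}\circ\Psi_m=h_m(I)$, where the $\Psi_m$ are symplectic, and $\Psi_m\to{\rm id}$, $h_m\to h$ uniformly near $0$. In Steps 1 and 2, the form $Q$, and the functions $\omega,\kappa,\beta$ and their derivatives when written without argument, are taken at $\rho_*$.

Apply Vinogradov's theorem with $\alpha=1/(2+4\beta)$. We get primes $\ell\equiv-1\pmod{47}$, $\ell\to\infty$, and even integers $q$ such that $k=\ell-q$ satisfies $k-2q\beta\to0$. Let $\rho_0$ be the point near $\rho_*$ with $\beta(\rho_0)=k/2q$, and put
$$\epsilon^2=|\rho_*-\rho_0|,\qquad T_0=4\pi q/\kappa(\rho_0),\qquad\delta=T_0\epsilon^2 .$$
Then $\epsilon>0$, $\delta\to0$ and $T_0\,\omega(\rho_0)=2\pi(2q,k)$. Passing to a subsequence we can assume that $\sigma_*=(\rho_*-\rho_0)/\epsilon^2=\pm1$ is constant.

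Substitute $u=\epsilon Z$, $\rho=\rho_0+\epsilon^2\sigma$, $T=T_0(1+\epsilon^2\theta)$, and now write $I=I(Z)$. By (\ref{near}),
$$\epsilon^{-2}\,TH_\rho=2\pi(2qI_1+kI_2)+\delta\bigl(G+O(\epsilon)\bigr),\qquad G=(\theta\omega+\sigma\omega')\cdot I+Q(I).$$
The first term generates a rotation of period one that preserves $G$. Let $\phi$ be the time one map of this Hamiltonian, that is, the time $T$ map of $H_\rho$. Passing to the rotating frame we see that, as $\ell\to\infty$,
\begin{equation}\label{lim}
F(Z,\theta,\sigma):=\delta^{-1}\bigl(\phi(Z)-Z\bigr)\longrightarrow X_G(Z)
\end{equation}
uniformly on compact subsets of $\mathbb{C}^6$.

\medskip
\noindent{\bf Step 2. Periodic points.} Since $\beta'\neq0$, the vectors $\omega,\omega'$ are independent. Hence the equation
$$\nabla_IG=\theta\omega+\sigma\omega'+\nabla Q(I)=0$$
has a unique solution $(\theta,\sigma)=\Lambda(Z)=(\theta_0(Z),\sigma_0(Z))$, which is linear in $I$. The function $\sigma_0$ is not identically zero. Otherwise $\nabla Q$ would always be parallel to $\omega$, and at $I=(\beta,-1)$ we would get $2\tau=I\cdot\nabla Q=0$.

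So there is a point $Z^0$ with four nonzero coordinates and $\sigma_0(Z^0)=\sigma_*$. Choose $0<R_1<R_2$ such that the moduli of these coordinates lie in $(R_1,R_2)$. Let $\Delta$ be the polydisc of radius $R_2$. For each choice of coordinates $a\in\{x_1,y_1\}$, $b\in\{x_2,y_2\}$ consider the connected open set
$$\Omega_{ab}=\{Z\in\Delta\,;\ |a|>R_1,\ |b|>R_1\}.$$
By (\ref{lim}), on $\Omega_{ab}$ the pair $(F_a/a,\,F_b/b)$ converges, with its derivatives, to $(\pm i\,\partial G/\partial I_1,\ \pm i\,\partial G/\partial I_2)$. This limit is an invertible affine function of $(\theta,\sigma)$. Hence, for large $\ell$, the two equations $F_a=F_b=0$ have exactly one solution $(\theta,\sigma)=\Lambda_{ab}(Z)$ within distance $1$ of $\Lambda(Z)$, and $\Lambda_{ab}$ is holomorphic on $\Omega_{ab}$.

\begin{claim}\label{all}
For large $\ell$, all four components of $F(Z,\Lambda_{ab}(Z))$ vanish on $\Omega_{ab}$.
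\end{claim}

\noindent{\bf Proof of Claim \ref{all}.} Put $\sigma_m=(\rho_m-\rho_0)/\epsilon^2$ and
$$E_m(Z)=\frac1{\epsilon^2}\Bigl(\frac{\partial_2h_m}{\partial_1h_m}-\frac{k}{2q}\Bigr),\qquad
\theta_m(Z)=\frac1{\epsilon^2}\Bigl(\frac{\kappa(\rho_0)}{\partial_1h_m}-1\Bigr),$$
with the derivatives evaluated at $I(\Psi_m^{-1}(\epsilon Z))$. The flow of $h_m$ is a rotation with frequencies $\partial_1h_m$, $\partial_2h_m$. So $F(Z,\theta_m(Z),\sigma_m)=0$ whenever $E_m(Z)=0$.

Let first $m\to\infty$ and then $\ell\to\infty$. Locally uniformly,
$$\sigma_m\to\sigma_*,\qquad E_m\to\beta'\,(\sigma_*-\sigma_0(Z)),\qquad\theta_m\to-(\sigma_*\kappa'+\partial_1Q)/\kappa .$$
The second limit is not constant and vanishes at $Z^0$. The third equals $\theta_0$ at $Z^0$. Take a small ball $B$ centered at $Z^0$ and contained in all four sets $\Omega_{ab}$, and fix a large $\ell$. For all large $m$ the pair $(\theta_m,\sigma_m)$ is within distance $1$ of $\Lambda$ on $B$. By Hurwitz's theorem the hypersurface $M_m=\{Z\in B\,;\,E_m(Z)=0\}$ meets the concentric ball of half the radius.

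By uniqueness, $\Lambda_{ab}=(\theta_m,\sigma_m)$ on $M_m$. The $\sigma_m$ are distinct, so the $M_m$ are pairwise disjoint, and $F(Z,\Lambda_{ab}(Z))$ vanishes on all of them. But only finitely many irreducible components of the zero set of a nonzero holomorphic function can meet a compact set. This proves the Claim.

\medskip
\noindent{\bf Step 3. Extension to the equilibrium.} Fix a large $\ell$. By the Claim and uniqueness, the four maps $\Lambda_{ab}$ agree on overlaps. They define a holomorphic map on $A\times A$, where
$$A=\{(x,y)\in\mathbb{C}^2\,;\ R_1<\max(|x|,|y|)<R_2\}.$$
By Hartogs' theorem, applied in each factor, this map extends to $\Delta$. By the maximum principle the extension stays within distance $1$ of $\Lambda$, and by analytic continuation it still solves $F=0$. So there are holomorphic functions $T(u)$, $\rho(u)$ near $u=0$ such that
\begin{equation}\label{per}
\mbox{every $u$ near $0$ is fixed by the time $T(u)$ map of $H_{\rho(u)}$.}
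\end{equation}
Linearizing at $u=0$ we get $T(0)\,\omega(\rho(0))\in2\pi\Z^2$. This vector differs from $2\pi(2q,k)$ by $O(\delta)$, so the two are equal. Since $\beta$ is injective near $\rho_*$, it follows that $\rho(0)=\rho_0$ and $T(0)=T_0$.

\medskip
\noindent{\bf Step 4. The resonant coefficient.} Let $\Xi_\rho$ be the change to the coordinates of (\ref{nf}). The map $u\mapsto\Xi_{\rho(u)}(u)$ is invertible near $0$, so (\ref{per}) also holds in those coordinates. Let $\widehat H_\rho$ be (\ref{nf}) without its remainder, and let $Y$ be the vector field of
$$T\widehat H_\rho-2\pi(2qI_1+kI_2).$$
The two terms commute. So the time one map $\phi_Y$ is the time $T$ map of $\widehat H_\rho$, which differs from that of $H_\rho$ by $O(|u|^N)$. For $(u,T,\rho)$ near $(0,T_0,\rho_0)$ the derivative of $Y$ in $u$ is small, and therefore $|\phi_Y(u)-u|\geq\frac12|Y(u)|$. Thus (\ref{per}) gives $Y(u)=O(|u|^N)$ when $T=T(u)$ and $\rho=\rho(u)$.

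On the plane $y_1=x_2=0$ the $y_1$-component of $Y$ is
$$-i\,k\,T(u)\,\gamma(\rho(u))\,x_1^{k-1}y_2^{2q},$$
and this monomial has degree $N-1$. Hence $\gamma(\rho_0)=0$, a contradiction.\fin

\section{Proof of the Corollary to Theorem B.}

Near the circular orbit we use the coordinates $(u,\rho,\varphi)$, and expand
$$F=\sum_n F_n(u,\rho)\exp(in\varphi).$$
By rotational symmetry each term is a first integral. Suppose that $F_n$ is not identically zero. Take a monomial $x_1^{a_1}y_1^{b_1}x_2^{a_2}y_2^{b_2}$ of lowest degree in $F_n$; its coefficient is a nonzero analytic function of $\rho$. The terms of lowest degree in the equation for a first integral give
$$n\Omega+m_1\kappa+m_2\nu=0,\qquad m_j=a_j-b_j,\quad\Omega=K/\rho^2,$$
for all $\rho$ in an interval. Since $\kappa^2+\nu^2=2\Omega^2$, we get
$$n^2(1+\beta^2)=2(m_1+m_2\beta)^2 .$$
As $\beta$ is not constant, this is a polynomial identity in $\beta$. Hence $n^2=2m_1^2$, and $n=0$.

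Thus $F=F_0(u,\rho)$. By Theorem B, $d_uF\wedge d_uH_\rho=0$ for a dense set of $\rho$, and so for all $\rho$. This says that the differentials of $F$, of the energy and of $K$ are dependent near the orbit. By analyticity they are dependent in the whole domain of $F$.\fin

\section{Proof of Theorem C: Hyperbolic Spiral Orbits.}

The resonances of Theorem A at which $\beta'\neq0$ are dense among the stable radii, so it is enough to work at one of them, $\rho_0$. With Theorem A available, the argument is Poincar\'e's classical one.

Let $(I,\phi_1,\phi_2)$ be real action-angle variables for (\ref{nf}) and let $n=(k,-2q)$. Then $n\cdot\omega=0$ and $n\cdot\omega'\neq0$ at $\rho_0$. Choose the real number $\sigma$ so that
$$n\cdot\bigl(\sigma\omega'+\nabla Q(I^0)\bigr)=0,\qquad I^0=(1,1).$$
Put $\rho=\rho_0+\epsilon^2\sigma$, replace $I$ by $\epsilon^2I$ and divide the Hamiltonian by $\epsilon^2$. Near $I^0$ it becomes
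$$\omega\cdot I+\epsilon^2\bigl(\sigma\omega'\cdot I+Q(I)+\epsilon^2P_\epsilon(I)\bigr)+2|\gamma|\,\epsilon^{N-2}I_1^{k/2}I_2^{q}\cos\psi+O(\epsilon^{N-1}),$$
where $P_\epsilon$ is a polynomial depending analytically on $\epsilon$, and $\psi=k\phi_1-2q\phi_2+{\rm const}$.

Complete $n$ to a basis $n,n'$ of $\Z^2$. Put $\chi=n'\cdot(\phi_1,\phi_2)$ and $I=Ln+Mn'$, and let $(L^0,M^0)$ correspond to $I^0$. Then $\omega\cdot I=cM$ with $c\neq0$. On the energy level $cM^0$ we solve for $M$ and use $\chi$ as time. The new Hamiltonian is
$$M^0-M=\epsilon^2A_\epsilon(L)+\epsilon^{N-2}\bigl(B(L)\cos\psi+O(\epsilon)\bigr),$$
where $A_0'(L^0)=0$, $A_0''=8q^2\tau/c\neq0$, and $B(L^0)\neq0$ because $\gamma\neq0$. Its period map $\Pi$ changes $\psi$ and $L$ by
$$2\pi\epsilon^2\bigl(A_0'(L)+O(\epsilon)\bigr)\qquad\mbox{and}\qquad 2\pi\epsilon^{N-2}\bigl(B(L)\sin\psi+O(\epsilon)\bigr),$$
with remainders that can be differentiated. By the implicit function theorem, for small $\epsilon$ the map $\Pi$ has fixed points near $(\psi,L)=(0,L^0)$ and $(\pi,L^0)$. Since $\Pi$ preserves area, at these points
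$${\rm tr}\,d\Pi-2=-\det(d\Pi-{\rm id})=4\pi^2\epsilon^N\bigl(\pm A_0''B(L^0)+O(\epsilon)\bigr).$$
So one of them is hyperbolic and the other is elliptic. As $\epsilon\to0$ the corresponding spiral orbits tend to the circular orbit of radius $\rho_0$.\fin

\section{Some Generalizations.}

First we add a central mass to the circle, as for a planet with a ring.

\begin{prop}
Theorems A (i), B, C and the Corollary hold for $V=V_{-1,1}-m/R$, for every algebraic number $m>0$.
\end{prop}

\noindent{\bf Proof.} Only Theorem A has to be checked. Let $g_{\cal C}$ be the function $g$ of section 2.1 for the circle alone, so that now $g=g_{\cal C}+m/r$. At a prime resonance put $t=m/(\rho g)$. Equation (\ref{res}) gives $g_{\cal C}/g=1-t$ and $Dg_{\cal C}/g=t-b$. Hence the numbers $n!\,(2j)!\,W_{nj}$ are polynomials in $s,t$ over $\Z_{(\ell)}$, and for $t=0$ these are the polynomials found for the circle.

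Let $\lambda=\rho^{-2}$, and let ${\bf K},{\bf E}$ be the complete elliptic integrals with parameter $\lambda$. By (\ref{ode}) and formula (\ref{ell}) below, the field $\Q(m,s,t)$ contains $\lambda$, ${\bf K}/\pi$ and ${\bf E}/\pi$. By a theorem of Chudnovsky (\cite[chapter 7]{Ch}, see also \cite{W}), for $0<\lambda<1$ at least two of these three numbers are algebraically independent. So $s,t$ are algebraically independent. Let $\Oc$ be the localization of $\Z[s,t]$ at $(\ell)$. Setting $t=0$ shows that $W_{11}$ and $\ell!\,W_{\ell0}$ are units, and Proposition \ref{key} applies.\fin

Next we add higher zonal harmonics, even or odd.

\begin{prop}
Let $V$ be one of the potentials $V_{\mu,e}$, $V_J$. Let $P=O(R^{-4})$ be axisymmetric and harmonic near infinity. For all but countably many real $t$, the conclusion of Theorem B holds for the sufficiently distant circular orbits of $V+tP$.
\end{prop}

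\noindent{\bf Proof.} Let $t$ range over a bounded interval that contains $0$. After rescaling lengths by $K^2$, the reduced problem is an analytic perturbation of the Kepler problem, with parameters $t$ and $\lambda=K^{-2}$. For small $\lambda$ it has an elliptic equilibrium. The diagonal entries of the Hessian of $U$ there differ by $6J\lambda^2+O(\lambda^3)$, where $J\neq0$ is the quadrupole coefficient of $V$, and the other entry is $O(\lambda^3)$. So the frequencies are analytic in $(\lambda,t)$ and $\beta^2=1+6J\lambda^2+O(\lambda^3)$.

We can therefore use $(\beta,t)$ as parameters, with $\beta$ in an open interval that has $1$ as an endpoint. At each resonance of Theorem A in this interval, $|\gamma|^2$ and $\tau$ are analytic functions of $t$ that do not vanish at $t=0$. Discard their zeros, which form a countable set, and apply Proposition \ref{dyn}.\fin

\appendix
\section{Proof of Lemma \ref{trans}.}

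Write $f_\mu$ for the function (\ref{series}), with $e$ fixed. It is negative, being the potential of a positive mass. Suppose that $\rho$ is algebraic. Since $\mu\neq0$, equations (\ref{ode}) and (\ref{res}) show that $Df_\mu/f_\mu$ is algebraic at $\rho$.

For $\mu\geq1$ the series gives
$$(D-\mu)f_\mu=-(\mu+1)f_{\mu-2}.$$
Together with (\ref{ode}), this shows that $Df_{\mu-2}/f_{\mu-2}$ is also algebraic at $\rho$. Repeating this step, we find that $Df_0/f_0$ or $Df_{-1}/f_{-1}$ is algebraic at $\rho$.

In the first case, $-f_0$ is $\arcsin(1/r)$ or ${\rm arsinh}(1/r)$, and $Df_0=(r^2-e)^{-1/2}$. So $f_0(\rho)$ is a nonzero algebraic number whose sine or hyperbolic sine is algebraic. This contradicts the Hermite--Lindemann theorem.

In the second case put $\lambda=e/r^2$. Then
\begin{equation}\label{ell}
f_{-1}=-\frac{2\,{\bf K}(\lambda)}{\pi r},\qquad Df_{-1}=\frac{2\,{\bf E}(\lambda)}{\pi r(1-\lambda)} .
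\end{equation}
So ${\bf E}(\lambda)/{\bf K}(\lambda)$ is algebraic at an algebraic $\lambda\neq0,1$. But by Schneider's theorem (\cite{Sc}, see also \cite{W}), on an elliptic curve with algebraic invariants the quotient of a quasi-period by the corresponding nonzero period is transcendental. This says that ${\bf E}(\lambda)/{\bf K}(\lambda)$ is transcendental, a contradiction.\fin

\end{document}
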